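# The p-adic Artin formalism for f ⊗ g ⊗ gᶜ

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### 1.1 The conjecture and what was known

Let $\mathbf f,\mathbf g$ be Hida families, with $\mathbf f$ of trivial tame character and root number $-1$. Let $\mathcal L^{\mathbf g}(\kappa,\lambda)$ be the restriction of Hsieh's $\mathbf g$-dominant $p$-adic $L$-function of $\mathbf f\otimes\mathbf g\otimes\mathbf g^c$ to the plane $(\kappa,\lambda,\lambda)$. This plane contains no point of interpolation. Büyükboduk and Sakamoto [BS, Conj. 2.1] nevertheless conjecture that
$$(\mathcal L^{\mathbf g})^2=\mathscr C(\kappa)\cdot\mathcal L^{\rm ad}(\kappa,\lambda)\cdot{\rm Log}_{\omega_{\mathbf f}}({\rm BK}^\dagger_{\mathbf f}),\tag{1}$$
where $\mathcal L^{\rm ad}$ should interpolate the central values of $f\otimes{\rm Ad}\,g$. The best results I know are these.

- Gross and Dasgupta proved analogous factorisations for Katz and Rankin–Selberg $p$-adic $L$-functions.
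- [BS] proves the analogue of (1) for Selmer complexes.
- Büyükboduk–Casazza [BC] prove (1) when $\mathbf g$ has CM.
- Büyükboduk–Casazza–Pal–de Vera-Piquero reduce the general case to a conjectural Gross–Kudla height formula (see [BS, App. A]).

I know of no unconditional proof for any non-CM family $\mathbf g$. This paper proves the factorisation for non-CM families, without using heights. It follows from a formula valid for arbitrary tame levels and for non-ordinary $f$.

### 1.2 The main formula

Fix an odd prime $p$, a field isomorphism $\mathbb C\cong\mathbb C_p$, and the following data.

- A newform $f$ of weight $2k$, trivial character, level $N_f$ prime to $p$, and root number $-1$.
- A non-CM newform $g$ of weight $w>k$, any character, and level $N_g$ prime to $p$. We assume $g$ is ordinary, with Hecke roots $\alpha$ (a unit) and $\beta$ at $p$. Put $\gamma=\beta/\alpha$.
- An imaginary quadratic field $K$, of discriminant $D$ and character $\epsilon_K$, in which all primes dividing $pN_f$ split.
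- A finite set $S\not\ni p$ of primes containing those dividing $2DN_fN_g$.

Let $\Pi,\tau$ be the unitary automorphic representations of $f,g$. View $v\in\Pi_S$ as a modular form of level prime to $p$. With $d=q\,d/dq$, put
$$F_v=d^{-k}v^{[p]}=\sum_{p\nmid n}n^{-k}a_n(v)q^n .$$
This is a $p$-adic modular function, that is, it has weight $0$.

Hida's projector $e$ identifies $\tau_S$ with the $\tau$-part of the ordinary forms of weight $w$. Let $m_v\in{\rm End}(\tau_S)$ be multiplication by $F_v$, followed by $e$ and projection to this part. For a finite-rank operator $A\in\tau_S\otimes\tau_S^\vee$, put
$$\mathcal P(v,A)={\rm tr}(A\,m_v),\qquad \mathcal H_K(f)=\sum_{\mathfrak a\in{\rm Cl}_K}F_f(x_{\mathfrak a}),$$
where the $x_{\mathfrak a}$ form a class group orbit of Heegner points on $X_0(N_f)$. Thus $\mathcal P$ is the value of the $g$-dominant triple product $p$-adic $L$-function on arbitrary test vectors, and $\mathcal H_K$ is the Bertolini–Darmon–Prasanna value.

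Ichino's normalised local integral is
$$I(v,A)=\frac{L_S(1,{\rm Ad}\,\tau)^2}{L_S(\frac12,\Pi\times\tau\times\tau^\vee)}\int_{{\rm PGL}_2(\mathbb Q_S)}(yv,v)\,{\rm tr}\big(\tau(y)A\tau(y)^{-1}A^t\big)\,dy .$$
Here $(v,v')=\int v(a)v'(-a)\,d^\times a$ in the Kirillov model with $f(1)=1$. The transpose is determined by $\tau(x)^t=\tau(\det(x)x^{-1})$.

**Theorem A.** *There is a constant $c>0$, depending only on $p,S,K$, such that for all $f,g,v,A$ as above*
$$\Lambda(\tfrac12,\Pi\otimes\epsilon_K)\,\mathcal P(v,A)^2=(-1)^{k-1}c\,\mathcal E^2\,\frac{\Lambda(\frac12,\Pi\times{\rm Ad}\,\tau)}{\Lambda(1,{\rm Ad}\,\tau)^2}\,\mathcal H_K(f)^2\,I(v,A),$$
*where*
$$\mathcal E=\frac{1-a_p(f)p^{-k}\gamma+p^{-1}\gamma^2}{(1-\gamma)(1-\gamma/p)}.$$

The gamma factors of the three completed $L$-values are, in order, $\Gamma_{\mathbb C}(k)$, $\ \Gamma_{\mathbb C}(k)\Gamma_{\mathbb C}(w-k)\Gamma_{\mathbb C}(w+k-1)$, and $\Gamma_{\mathbb R}(2)\Gamma_{\mathbb C}(w)$.

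### 1.3 Families

Assume the hypotheses under which [BS] defines $\mathcal L^{\mathbf g}$: (Irr), (Dist), squarefree tame levels, and all finite local signs $+1$. Assume $\mathbf g$ is non-CM.

Call $(\kappa,\lambda)$ *good* if it comes from a pair $(f,g)$ as in §1.2 and the chosen square root of the weight character of $\mathbf f$ specialises to $z^k$. Good points are Zariski dense, and the parities of $k$ and $w$ are constant on them. The $q$-expansions $F_f$ interpolate along $\mathbf f$, so $\mathcal H_K$ is an analytic function of $\kappa$.

Let $\mathcal L_K$ be the central Mazur–Kitagawa function of $\mathbf f\otimes\epsilon_K$. After removing an elementary unit,
$$\mathcal L_K(\kappa)=(1-\beta_fp^{-k})^2\Lambda(\tfrac12,\Pi\otimes\epsilon_K)/\Omega_\kappa,$$
where $\Omega_\kappa$ is the complex period divided by the $p$-adic one. By non-vanishing of quadratic twists (Waldspurger), we may choose $K$, with $2$ split, so that $\mathcal L_K\neq0$.

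The required value of $\mathcal L^{\rm ad}$ at a good point is
$$\big[(1-\beta_fp^{-k})(1-\alpha_fp^{-k}\gamma)(1-\beta_fp^{-k}\gamma)\big]^2\,\frac{\Lambda(\frac12,\Pi\times{\rm Ad}\,\tau)}{\Omega_\kappa\,\Omega_g^2},\tag{2}$$
with $\Omega_g$ the modified Hida period. In [BS, Conj. 3.3] the bracket is printed without the square. I use the Coates–Perrin-Riou normalisation, which has it.

The comparison of Heegner and Beilinson–Kato classes is due to Bertolini–Darmon–Venerucci [BDV]. In the family form of [BC], used in [BS, App. A.1], it reads
$$\mathcal H_K^2=\mathscr C_K\cdot\mathcal L_K\cdot{\rm Log}_{\omega_{\mathbf f}}({\rm BK}^\dagger_{\mathbf f}),\tag{3}$$
with $\mathscr C_K$ an explicit nonzero function of $\kappa$.

**Theorem B.** *There is a constant $C\ne0$ with the following properties.*

1. *If $\mathcal H_K\ne0$, there is a meromorphic function $\mathcal L^{\rm ad}$ that, off finitely many lines $\kappa={\rm const}$, is regular and takes the value (2) at all good points. It satisfies*
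$$(\mathcal L^{\mathbf g})^2=C\cdot\mathcal L^{\rm ad}\cdot\mathcal H_K^2/\mathcal L_K .$$
2. *If $\mathcal H_K=0$, then $\mathcal L^{\mathbf g}=0$.*

*Hence, by (3), the factorisation (1) holds with $\mathscr C=C\,\mathscr C_K$. In case 2 both sides vanish.*

**Corollary C.** *In §1.2, let $f$ correspond to an elliptic curve, ordinary or supersingular at $p$. Suppose all finite local signs of $\Pi\times\tau\times\tau^\vee$ are $+1$. Then $\mathcal P\neq0$ if and only if $L(s,\Pi\times\tau\times\tau^\vee)$ has a simple zero at the centre.*

**What is not proved.** I do not evaluate $C$, so I do not check the closed formula for $\mathscr C$ printed in [BS]. I also do not prove their separate conjecture that $\mathcal L^{\rm ad}$ exists integrally.

### 1.4 Method

Because $F_v$ has weight $0$, the number $\mathcal P$ is part of a trace. Section 3 computes this trace as a limit of sums of CM values of $F_v$. Section 4 shows that these values are Fourier coefficients of a form of half-integral weight. Sections 5 and 6 then identify $\mathcal P$ and $\mathcal H_K$ as two periods of that one form.

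The trace formula is a $p$-adic analogue of Zagier's extension of the Eichler–Selberg formula. Its proof is in the style of Monsky and Anderson. Section 4 adapts the embedding trick of Zagier and Yuan–Zhang–Zhang. The see-saw in §6 is related to Xue's work on the arithmetic Gan–Gross–Prasad conjecture, which [BS] mentions as a possible route. The Plancherel argument there follows an idea of Sakellaridis and Gan–Wan. References are quoted from memory.

## 2. Conventions

The symbol $\doteq$ means equality up to a positive factor depending only on $p,S,K$. By Deligne, $\Pi$ and $\tau$ are tempered. In particular $\mathcal E$ is finite and nonzero.

**Modular curves.** Let $\mathbb A'$ be the adeles away from $p\infty$, and put $G'={\rm GL}_2(\mathbb A')$. Standard maximal compact subgroups have volume $1$.

For a neat open $J\subset{\rm GL}_2(\hat{\mathbb Z}')$, the curve $Y_J$ classifies elliptic curves $E$ up to prime-to-$p$ isogeny, with a $J$-orbit of isomorphisms $\eta:\mathbb A'^2\to V^pE$. Degrees refer to the representative whose prime-to-$p$ Tate module is $\eta(\hat{\mathbb Z}'^2)$. The group $G'$ acts in weight $w$ by
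$$(xu)(E,\eta)=|\det x|^{-w/2}u(E,\eta x).$$
This action commutes with products and with $d$, so $v\mapsto F_v$ is equivariant.

Let ${\rm Fr}$ be the quotient by the canonical subgroup, with the image level structure. It lifts Frobenius. Let $U$ be the corresponding Atkin operator, so $e=\lim U^{r!}$.

Twisting by a character unramified at $p$ is multiplication by a locally constant function on the tower. It commutes with $e$ and $F_v$. So $\mathcal P$ is unchanged when $\tau$ is twisted.

**Kirillov models.** Use the character $\psi$ of $\mathbb A/\mathbb Q$ with $\psi_\infty(x)=e^{2\pi ix}$. Let $W^\circ$ be the normalised spherical Kirillov function of $\tau$ outside $S$. For $W\in\tau_S$ put
$$g_W=\sum_{n\in\mathbb Q_{>0}}n^{w/2}W(n)W^\circ(n)q^n .$$
These are exactly the classical forms of level supported on $S$ that belong to twists of $g$. We call this space the $[g]$-part.

Since $g$ is non-CM, the primes with $a_\ell(g)=0$ have density zero (Serre). So the $n$ prime to $p$ with $W^\circ(n)\neq0$ are dense in $\mathbb Q_S^\times$. Also, the Rankin–Selberg method gives
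$$\langle g_W,g_{W'}\rangle\doteq\Gamma(w)(4\pi)^{-w}L^S(1,{\rm Ad}\,\tau)\int W\overline{W'}\,d^\times a.\tag{4}$$
Petersson products are taken on ${\rm SL}_2(\mathbb Q)\backslash{\rm SL}_2(\mathbb A)$, and $L^S$ omits $S\cup\{\infty\}$.

**Weil representations.** Write $M_2=\mathbb Q\oplus V$, with $V$ the trace-zero matrices, so that $\det(t+x)=t^2+\det x$. We write $\omega$ for the Weil representations of these quadratic spaces. Unless stated otherwise, Schwartz functions are the characteristic function of the integral points outside $S$. We use the following result ([Wa]; also [GS, Thms. 1.4, 8.1]).

**(Θ)** *For tempered $\Pi_\ell$, the coinvariant space $\sigma_\ell=(\mathcal S(V_\ell)\otimes\Pi_\ell)_{{\rm PGL}_2(\mathbb Q_\ell)}$ is an irreducible representation of ${\rm Mp}_2(\mathbb Q_\ell)$. The involution $\phi(x)\mapsto\phi(-x)$ acts on it by $\varepsilon(\frac12,\Pi_\ell)$.*

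## 3. A trace formula

Let $\delta\in\mathbb Z_p^\times$ with $\delta^2\in\mathbb Q_{<0}$. For $\phi\in\mathcal S(V(\mathbb A'))$ and a $p$-adic modular function $F$, put
$$Z(\delta,\phi,F)={\rm vol}(J)\sum_{(E,\eta,x)}\phi(\eta^{-1}x\eta)F(E,\eta).$$
The sum runs over points of $Y_J(\mathbb C_p)$ with an element $x\in{\rm End}(E)\otimes\mathbb Z_{(p)}$ acting on ${\rm Lie}\,E$ by $\delta$. Such an $E$ is a canonical lift, because $\mathbb Z_{(p)}[x]$ is maximal and split at $p$. The expression is independent of small $J$, and is invariant under the simultaneous action of $G'$ on $\phi$ and $F$.

For $\Phi\in\mathcal S(M_2(\mathbb A'))$ and positive $n\in\mathbb Z_{(p)}$, define an operator on forms of weight $w$:
$$T(n,\Phi)=U^{{\rm ord}_pn}\int_{\det x\in n\hat{\mathbb Z}'^\times}\Phi(x)|\det x|^{1-w/2}\,x\,dx .$$

**Theorem 3.1.** *For $\Phi=\phi_1\otimes\phi$ and $J$ small enough,*
$${\rm tr}\big(T(n,\Phi)\,e\,F\mid M_w^{\rm ord}(J)\big)=-\lim_{r\to\infty}\sum_t\phi_1(t)(2t)^{w-2}Z(\delta_t,\phi,F).$$
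*Here $t\in\mathbb Z_{(p)}^\times$ satisfies $t^2<np^{r!}$, and $\delta_t$ is the square root of $t^2-np^{r!}$ congruent to $-t$.*

*Proof.* By linearity we may take all data integral over $\mathbb Z_p$, and work over $R=\mathbb Z/p^s$. Let $Y$ be the ordinary locus of $Y_J$ over $R$. It is the complement in the compactified curve of a relative divisor $\partial$, supported on the cusps and supersingular points.

*Step 1: traces.* Let $M=H^0(Y,\underline\omega^w)$, and let $M_i$ consist of the sections with poles bounded by $i\partial$. For $i\gg0$ these modules are finite free, with free successive quotients. Filter in the same way the module $M(Q)$ of sections allowed a simple pole along a section $Q$ of $Y$.

Say that a linear map has *rate* $\rho$ if it sends step $i$ into step $\rho i+O(1)$. An endomorphism of rate $<1$ has a trace, namely its trace on any large step. This trace is additive. If $\Theta$ has rate $<1$ and $z$ is multiplication by a function, then ${\rm tr}(z\Theta)={\rm tr}(\Theta z)$, as one sees on finite steps.

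The operator $U$ has rate $1/p$. To see this, choose a function with polar divisor exactly a positive multiple of $\partial$. Let $y$ be its $p^{s-1}$-th power, with polar divisor $i_0\partial$. Then ${\rm Fr}^*y=y^p$, so $U(y^pu)=yU(u)$. The claim follows because $M_{i+pi_0}=M_i+y^pM_i$ for large $i$.

Hence $e$ exists on $M$, and $eM$ is finite free. Since $U$ divides pole orders at cusps by $p$, we have $eM=M_w^{\rm ord}(J)/p^s$.

*Step 2: localisation.* The operator $T(np^{r!},\Phi)$ is a sum over finitely many double cosets $JxJ$, with coefficients ${\rm vol}(J)\Phi(x)$. Fix one coset, and put $m={\rm ord}_p(np^{r!})$.

Let $\mathcal C$ classify $\mathbb Z_{(p)}$-isogenies $\varphi:(E',\eta')\to(E,\eta)$ with $p$-part ${\rm Fr}^m$ and $\eta^{-1}\varphi\eta'\in JxJ$. The source map $a:\mathcal C\to Y$ is finite étale. The target map $b$ is ${\rm Fr}^m$ composed with a finite étale map.

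The operator of the coset is $(\deg\varphi)^{-1}\sum\hat\varphi^*$. Under the Kodaira–Spencer isomorphism $\underline\omega^w=\Omega^1\otimes\underline\omega^{w-2}$, it is the case $h=1$ of
$$T_h(u)={\rm Tr}_b(h\cdot\iota\,a^*u),\qquad \iota=(\hat\varphi^*)^{\otimes(w-2)},\quad h\in\mathcal O(\mathcal C).$$
Here ${\rm Tr}_b$ is the trace on differentials.

Each $T_h$ is $U^m$ composed with a prime-to-$p$ correspondence. The latter extends to the compactifications, so it has a rate independent of $h$ and $m$. Take $m\geq s$ so large that all $T_h$ have rate $<1$.

For $y\in\mathcal O(Y)$ we have $T_{h\,a^*y}=T_hy$ and $T_{h\,b^*y}=yT_h$. So $h\mapsto{\rm tr}\,T_h$ kills the ideal of the fixed locus $\{a=b\}$. Since $db=0$, this locus is finite étale. After an unramified extension of $R$ it is a finite set of sections $P$, and
$${\rm tr}\,T_h=\sum_Pc_P\,h(P)$$
for some constants $c_P$.

*Step 3: $c_P=-\iota(P)$.* Put $Q=a(P)$. Choose $z\in\mathcal O(Y)$ that is a local equation for $Q$ and is nonzero modulo $p$ on every component. Then ${\rm div}(a^*z)=P+D'$, with $D'$ disjoint from $P$. Choose $h$ with $h(P)=1$ that vanishes on the divisor $D'+\sum_{P'\ne P}P'$.

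The function $h/a^*z$ has only a simple pole, along $P$. So $\Theta=T_{h/a^*z}$ maps $M$ to $M(Q)$, and
$$z\Theta=T_{h'},\qquad h'=h\,b^*z/a^*z .$$
The function $h'$ is regular and vanishes at every fixed point; at $P$ this holds because $db=0$. Hence ${\rm tr}(z\Theta)=0$. Division by $z$ changes pole orders along $\partial$ boundedly, so $\Theta$ has rate $<1$.

The endomorphism $\Theta z$ of $M(Q)$ equals $T_h$ on $M$. It acts on $M(Q)/M$ by $\iota(P)$, since ${\rm Tr}_b$ preserves residues. Thus $0={\rm tr}(\Theta z)=c_P+\iota(P)$.

*Step 4: conclusion.* Take $h=a^*F$ and sum over the double cosets. By Serre–Tate theory, the fixed points are the reductions of canonical lifts $(E,\eta)$ equipped with an endomorphism $\varphi$ of degree $np^{r!}$ whose dual is invertible on ${\rm Lie}\,E$.

Write $\varphi=t+x$ with ${\rm tr}\,x=0$. Then $t$ is a $p$-adic unit, $x$ acts on ${\rm Lie}\,E$ by $\delta_t$, and
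$$\iota(P)=(t-\delta_t)^{w-2}\equiv(2t)^{w-2}\pmod{p^m}.$$
So the $r$-th term on the right of the theorem equals ${\rm tr}(U^{r!}T(n,\Phi)F)$ modulo $p^s$. For large $r$, all these traces are computed on one step $M_i$. On that step the operators eventually equal $eT(n,\Phi)F$. ∎

## 4. The CM values are Fourier coefficients

Write $\phi^{(i)}(x)=\phi(p^{-i}x)$, where the scaling is applied only at $S$.

**Proposition 4.1.** *There is a linear map $H(\phi,v)=\sum_{m>0}c(m,\phi,v)q^m$ from $\mathcal S(V(\mathbb A_{\rm fin}))\otimes\Pi_{\rm fin}$ to cusp forms of weight $k+\frac12$. It is ${\rm PGL}_2(\mathbb A_{\rm fin})$-invariant and ${\rm Mp}_2(\mathbb A_{\rm fin})$-equivariant. For data standard outside $S$, for $\delta$ as in §3, and for $m\in\mathbb Z_{(p)}$, it satisfies*
$$c(-\delta^2,\phi,v)=\delta^{k-1}Z(\delta,\phi,F_v),\tag{5}$$
$$c(p^2m,\phi^{(1)},v)+\Big(\frac{-m}p\Big)p^{k-1}c(m,\phi,v)+p^{2k-1}c(m/p^2,\phi^{(-1)},v)=a_p(f)\,c(m,\phi,v).\tag{6}$$

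*Proof.* Here modular curves $Y$ are over $\mathbb Q$ and may have level at $p$. Cohomology is continuous étale cohomology, with scalars extended afterwards.

*Step 1: Heegner classes.* For an orthogonal local system $\mathbb W$, let $[\mathbb W]$ be the harmonic quotient of ${\rm Sym}^{k-1}\mathbb W$. Let $\mathbb V$ be the trace-zero endomorphisms of $V_pE$. Then $[\mathbb V]={\rm Sym}^{2k-2}(V_pE)(1-k)$.

A point $(E,\eta)$ with a quasi-endomorphism $x$ satisfying $x^2=-m$ carries the vector $x^{k-1}\in[\mathbb V]$. Summing the Gysin classes of these vectors, with weights $\phi(\eta^{-1}x\eta)$, gives
$$z(m,\phi)\in H^2(Y,[\mathbb V](1)).$$
This construction commutes with pullback and with ${\rm GL}_2(\mathbb A_{\rm fin})$.

*Step 2: modularity.* We claim that $\sum_m z(m,\phi)q^m$ is a cusp form of weight $k+\frac12$, equivariantly in $\phi$. For $k=1$ this is the Gross–Kohnen–Zagier theorem in the form of [Bo] and [YZZ], since the Hodge class is torsion on $Y$.

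Let $k>1$. Let $\mathcal X=Y\times_{\pi_0(Y)}Y$, the Shimura surface of $(M_2,\det)$, and let $\mathbb W={\rm Hom}(V_pE_1,V_pE_2)$. Quasi-isogenies $\varphi$ of degree $n$ define divisors on $\mathcal X$ carrying the sections $\varphi^{k-1}$. Weighting by $\Phi$ gives classes
$$z_{\mathcal X}(n,\Phi)\in H^2(\mathcal X,[\mathbb W](1)).$$
By Funke–Millson [FM], their Betti classes are the coefficients of a holomorphic form of weight $k+1$. This form is the class of a theta series, so it is equivariant in $\Phi$.

Geometrically $[\mathbb W]={\rm Sym}^{k-1}\boxtimes{\rm Sym}^{k-1}$. By Künneth, its geometric $H^0$ and $H^1$ vanish. By Hochschild–Serre, $H^2(\mathcal X,[\mathbb W](1))$ therefore injects into geometric cohomology. So modularity and equivariance hold for the classes $z_{\mathcal X}(n,\Phi)$ themselves.

Pull back to the diagonal and apply the projection $[\mathbb W]\to[\mathbb V]$, which sends $(t+x)^{k-1}$ to $x^{k-1}$. A scalar $\varphi$ then contributes zero. For non-scalar $\varphi=t+x$, the graph in $\mathfrak H^2$ meets the diagonal only if $\det x>0$, and then transversally at the fixed point of $x$. So the series of $\phi_1\otimes\phi$ pulls back to
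$$\Big(\sum_t\phi_1(t)q^{t^2}\Big)\Big(\sum_mz(m,\phi)q^m\Big).$$
Jacobi's series $\sum_{t\in\mathbb Z}q^{t^2}$ has no zero on $\mathfrak H$. Dividing by it proves convergence, modularity and equivariance. The constant term vanishes for every $\phi$, hence at every cusp.

*Step 3: logarithms.* The $\Pi$-part of the geometric $H^1$ of the tower is a direct summand $\Pi_{\rm fin}\otimes V_f$, with $V_f$ the self-dual Galois representation of $f$. Hochschild–Serre and pairing with $v$ turn $z(m,\phi)$ into a class in $H^1(\mathbb Q,V_f)$.

Take the Bloch–Kato logarithm $\log_{\omega_f}$ on the classes crystalline at $p$, and extend it to any linear functional on $H^1(\mathbb Q,V_f)$. Applying this functional defines $c(m,\phi,v)$.

We now use the Abel–Jacobi computation of [BDP, §§3.7–3.8]. It is written there on $X_1(M)$ with $p\nmid M$, and each geometric component of $Y_J$ is covered by such a curve. Let $G_v$ be the weight-zero component, in the unit-root splitting, of the Coleman primitive of $v$. The computation says two things.

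- At a canonical lift where $x$ acts on the Lie algebra by $\delta$, the class of $x^{k-1}$ is crystalline. Its logarithm against $v$ is $\delta^{k-1}G_v(E,\eta)$, up to a nonzero constant depending only on $k$.
- One has $\big(1-a_p(f)p^{-k}{\rm Fr}^*+p^{-1}{\rm Fr}^{*2}\big)G_v=(k-1)!\,F_v$.

Now ${\rm Fr}$ permutes the triples in $Z(\delta,\phi,\cdot)$ and preserves their weights. Also $1-a_p(f)p^{-k}+p^{-1}\ne0$. So, after rescaling $H$,
$$2c(-\delta^2,\phi,v)=\sum_\pm(\pm\delta)^{k-1}Z(\pm\delta,\phi,F_v).$$
Replacing $\delta$ by $-\delta$ in $Z$ is the same as replacing $\phi(x)$ by $\phi(-x)$. By (Θ), this multiplies $Z$ by $\prod_{\ell\in S}\varepsilon(\frac12,\Pi_\ell)$. This sign is $(-1)^{k-1}$, because the global root number is $-1$ and the archimedean one is $(-1)^k$. This proves (5).

*Step 4: the Hecke relation.* Put $L=V(\mathbb Z_p)$. On $\{\det x=m\}$, the characteristic functions of the $p+1$ neighbours of $L$ sum to
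$$1_{p^{-1}L}+\Big(\frac{-m}p\Big)1_L+p\,1_{pL}.$$
The corresponding Hecke operator acts on $v$ by $p^{1-k}a_p(f)$. Scaling $x$ by $p$ multiplies $x^{k-1}$ by $p^{k-1}$. Together with invariance, these facts give (6). ∎

## 5. $\mathcal P$ as a Rankin–Cohen coefficient

Write $j=w-k-1=2\nu+j_0$ with $j_0\in\{0,1\}$. Put $\mu=k+\frac12$ and $\mu'=j_0+\frac12$, and set
$$\lambda_{ab}=\frac1{a!\,b!\,\Gamma(\mu+a)\Gamma(\mu'+b)},\qquad \Sigma=\sum_{a+b=\nu}\lambda_{ab}=\frac{\binom{w-2}\nu}{\Gamma(\mu+\nu)\Gamma(\mu'+\nu)} .$$
The last equality is Vandermonde's identity.

For $\Phi=\phi_1\otimes\phi$, let $\vartheta=\sum_t\phi_1(t)t^{j_0}q^{t^2}$, and form the Rankin–Cohen bracket
$$\mathcal G(\Phi,v)=\Sigma^{-1}\sum_{a+b=\nu}(-1)^a\lambda_{ab}\,d^aH(\phi,v)\cdot d^b\vartheta .$$
Extend this linearly in $\Phi$. It is a cusp form of weight $w$, equivariant in $\Phi$. Its coefficients are
$$b(n,\Phi)=\sum_t\phi_1(t)P(t,n)\,c(n-t^2,\phi,v),\tag{7}$$
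where $P$ is a polynomial with $P(pt,p^2n)=p^jP(t,n)$ and $P(t,0)=t^j$.

For $a\in\mathbb Q_S^\times$, put $x_a={\rm diag}(a,1)$ and
$$\mathcal K\Phi(a)=|a|\int_{{\rm SL}_2(\mathbb Q_S)}\Phi(x_as)\,\tau(x_as)\,ds .$$

**Proposition 5.1.** *For $\Phi\in C_c^\infty({\rm GL}_2(\mathbb Q_S))$, the $[g]$-part of $\mathcal G(\Phi,v)$ is $g_W$ with*
$$W(a)=(-1)^k\,2^{2-w}\,\mathcal E^{-1}\,\mathcal P(v,\mathcal K\Phi(a)).$$

*Proof.* Let $g_W$ be the $[g]$-part, and let $b^\flat$ be the part of (7) with $p\nmid t$. For positive $n\in\mathbb Z_{(p)}^\times$, put $B_i=b(p^{2i}n,\Phi^{(i)})$ and $B_i^\flat=b^\flat(p^{2i}n,\Phi^{(i)})$.

Apply (6) to each term of $B_{i+1}-B^\flat_{i+1}$. For $i\geq1$, the Legendre symbol of $t^2-p^{2i}n$ is $1$ if $p\nmid t$ and $0$ otherwise. We obtain
$$B^\flat_{i+1}-p^{w-2}B^\flat_i=B_{i+1}-a_p(f)p^jB_i+p^{2w-3}B_{i-1}.\tag{8}$$

Replace $i$ by $i+r!/2$ and let $r\to\infty$. Denote the $p$-adic limits by tildes. The limit $\tilde B_i$ exists, as a coefficient of an ordinary projection. By Theorem 3.1, (5), and $\delta_t\equiv-t \pmod{p^{r!}}$,
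$$\tilde B_i^\flat=(-1)^k2^{2-w}\,{\rm tr}\big(T(p^{2i}n,\Phi^{(i)})\,e\,F_v\big).$$

Regard both limits as sequences in $n$. Decompose them under the Hecke operators $T_\ell$ with $\ell\equiv1$ modulo a high power of $\prod_{\ell'\in S}\ell'$. By Hida's classicality theorem, only classical eigensystems occur. Since $g$ is non-CM, its Galois representation is irreducible on open subgroups. So the eigensystem of $g$ picks out exactly the twists of $g$. We may therefore take $[g]$-parts in the limit of (8).

Put $X=p^{w-1}/\gamma$, a $p$-adic unit. The central character of $\tau_S$ takes the value $p^{w-1}/\alpha\beta$ at $p$. Equivariance under ${\rm diag}(p^{-i},p^i)\in{\rm SL}_2(\mathbb Q_S)$ gives
$$B_i^{[g]}=\Big(\frac{p^{w-1}}{\alpha\beta}\Big)^i\,\frac{\alpha^{2i+1}-\beta^{2i+1}}{\alpha-\beta}\,n^{w/2}W^\circ(n)W(n).$$
Hence
$$\tilde B_i^{[g]}=\frac{X^i}{1-\gamma}\,n^{w/2}W^\circ(n)W(n).$$

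On the ordinary part of a twist $\tau\otimes\chi$, the operator $T(p^{2i}n,\Phi^{(i)})$ acts as
$$X^in^{w/2}W^\circ(n)\int_{\mathbb Z_S^\times}\chi(u)\,\mathcal K\Phi(nu)\,d^\times u .$$
The twists are pairwise distinct and have the same $\mathcal P$. Summing over $\chi$ by Fourier inversion gives
$$\tilde B_i^{\flat[g]}=(-1)^k2^{2-w}X^in^{w/2}W^\circ(n)\,\mathcal P(v,\mathcal K\Phi(n)).$$

Insert these expressions in (8), using
$$p^{w-2}/X=\gamma/p,\qquad p^j/X=p^{-k}\gamma,\qquad p^{2w-3}/X^2=\gamma^2/p .$$
This proves the formula at every $n$ with $W^\circ(n)\ne0$. Such $n$ are dense, and both sides are locally constant. ∎

## 6. Proof of Theorem A

### 6.1 Two period formulas

Suppose first that $H$ vanishes on all data standard outside $S$. Then $\mathcal P=0$ by Proposition 5.1, and $\mathcal H_K(f)=0$ by (12) below. So the theorem holds.

Otherwise, by (Θ), the image of $H$ generates an irreducible cuspidal representation $\sigma$ of ${\rm Mp}_2$. By uniqueness of invariant Hermitian forms, there is a constant $\mathcal N$ with
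$$\langle H(\phi,v),H(\phi',v')\rangle=\mathcal N\int_{{\rm PGL}_2(\mathbb Q_S)}\langle y\phi,\phi'\rangle\langle yv,v'\rangle\,dy.\tag{9}$$
The integral converges absolutely, and §6.2 shows that it is not identically zero.

We use two known formulas. The first is Waldspurger's formula, in the form of [Q1]. For $h\in\sigma$ spherical outside $S$ and $m=|D|$, the $m$-th Whittaker coefficient satisfies
$$|\mathcal W_m(h)|^2\doteq\frac{L^S(\frac12,\Pi\otimes\epsilon_K)}{L^S(1,{\rm Ad}\,\Pi)}\int_{\mathbb R\times\mathbb Q_S}\big\langle\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)h,h\big\rangle\,\psi(-mb)\,db.\tag{10}$$

The second is Qiu's formula [Q2, Thm. 4.5]. Let $\xi$ be a vector, spherical outside $S$, in the tensor product of $\sigma$ with the rank-one Weil representation. On the left we view it as a sum of products $h\vartheta$. Then
$$|\langle\xi,g_W\rangle|^2\doteq\frac{L^S(\frac12,\Pi\times{\rm Ad}\,\tau)}{L^S(1,{\rm Ad}\,\Pi)L^S(1,{\rm Ad}\,\tau)}\int_{{\rm SL}_2(\mathbb R\times\mathbb Q_S)}\langle s\xi,\xi\rangle\overline{\langle sg_W,g_W\rangle}\,ds.\tag{11}$$

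Put $\mathcal N'=\mathcal N(4\pi)^k/\big(\Gamma(\mu)L^S(1,{\rm Ad}\,\Pi)\big)$. This unknown quantity will cancel.

### 6.2 The Heegner side

Take $\delta=\sqrt D$. The pairs $(E,x)$ in $Z(\delta,\cdot,\cdot)$ form one prime-to-$p$ isogeny class. Choose a Heegner point $(E_0,\eta_0)$. Let $x_0=\eta_0^{-1}x\eta_0$, with centraliser $T'\subset G'$. Unfolding gives
$$Z(\delta,\phi,F)=\int_{T'\backslash G'}\phi(y^{-1}x_0y)\int_{\mathcal O_{K,(p)}^\times\backslash T'}F(E_0,\eta_0ty)\,dt\,dy .$$
For $\ell\notin S$, the integrand is supported on $T_\ell\,{\rm GL}_2(\mathbb Z_\ell)$. At $S$, let $\phi$ be the characteristic function of a small neighbourhood of $x_0$, and let $o(\phi)>0$ be its orbital integral at $x_0$. Then (5) gives
$$c(|D|,\phi,f)\doteq o(\phi)\,\sqrt D^{\,k-1}\,\mathcal H_K(f).\tag{12}$$

Apply (10) to $h=H(\phi,f)$. The left side is $|c(m,\phi,f)|^2e^{-4\pi m}$. For a unit lowest-weight vector, the real integral is $(4\pi)^\mu m^{\mu-1}e^{-4\pi m}/\Gamma(\mu)$.

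At $S$, insert (9). Fourier inversion in $b$ restricts the $L^2$-product to $\{\det x=m\}$, which is the orbit of $x_0$. So the integral at $S$ is
$$\doteq\mathcal N\,o(\phi)^2\int_{K_S^\times/\mathbb Q_S^\times}\langle tf,f\rangle\,dt\doteq\mathcal N\,o(\phi)^2\,L_S(\tfrac12,\Pi)L_S(\tfrac12,\Pi\otimes\epsilon_K).$$
At a split prime, the last step holds because the toric integral is $|\int f(a)\,d^\times a|^2$. At a non-split prime, $\Pi_\ell$ is unramified and the integral is a sum of one or two values of the spherical function, with $\langle f,f\rangle_\ell\doteq L(1,{\rm Ad}\,\Pi_\ell)$. We conclude that
$$|\mathcal H_K(f)|^2\doteq\mathcal N'\,L_S(\tfrac12,\Pi)\,L(\tfrac12,\Pi\otimes\epsilon_K).\tag{13}$$

### 6.3 A local identity

Put $A(\Phi,W)=\int\mathcal K\Phi(a)\overline{W(a)}\,d^\times a$.

**Lemma 6.1.** *Let $\tau$ be any irreducible tempered representation of ${\rm GL}_2(\mathbb Q_\ell)$. For $\Phi_i\in C_c^\infty({\rm GL}_2(\mathbb Q_\ell))$ and a Kirillov vector $W\in C_c^\infty(\mathbb Q_\ell^\times)$,*
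$$\int_{{\rm SL}_2(\mathbb Q_\ell)}\langle\omega(s)\Phi_1,\Phi_2\rangle\overline{\langle\tau(s)W,W\rangle}\,ds=c_\ell\,{\rm tr}\big(A(\Phi_1,W)A(\Phi_2,W)^*\big),$$
*where $c_\ell>0$ is independent of $\tau$.*

*Proof.* View $\mathcal K\Phi_1$ as an operator-valued Kirillov function. Then $\mathcal K(\omega(s)\Phi_1)$ is its translate by $s$. For upper triangular $s$ this is immediate. For the Weyl element, take Mellin transforms. The assertion becomes the equality of the Godement–Jacquet and Whittaker gamma factors of all twists of $\tau$ [JL, §13]. The Bruhat decomposition gives the general case.

Apply the Plancherel formula for ${\rm SL}_2$ on each fibre of $\det$. Group together the constituents of each $\tau|_{{\rm SL}_2}$; they are distinct, and conjugate under ${\rm GL}_2$. This gives
$$\langle\omega(s)\Phi_1,\Phi_2\rangle=c_\ell\int{\rm tr}\big(\tau(s)B_\tau\big)\,d\mu_{\rm Pl}(\tau).$$
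Here $B_\tau$ is the finite-rank operator on the Kirillov model with kernel ${\rm tr}\big(\mathcal K\Phi_1(a)\mathcal K\Phi_2(a')^*\big)$.

If $\tau\cong\tau\otimes\chi$, this kernel vanishes unless $\chi(a/a')=1$. So $B_\tau$ preserves the constituents of $\tau|_{{\rm SL}_2}$. Plancherel inversion then gives, for almost all $\tau$,
$$\int\langle\omega(s)\Phi_1,\Phi_2\rangle\,\tau(s)^{-1}ds=c_\ell B_\tau .$$
Pairing with $W$ proves the lemma for almost all $\tau$.

Finally, $\langle\omega({\rm diag}(b,b^{-1}))\Phi_1,\Phi_2\rangle=O(|b|^2)$ for $|b|\le1$. So the integral converges uniformly in tempered families, and both sides are continuous in $\tau$. The lemma follows for all $\tau$. ∎

### 6.4 The triple product side

Any $A\in\tau_S\otimes\tau_S^\vee$ equals $A(\Phi,W)$ for some compactly supported $\Phi$ and $W$. Apply (11) to the vector $\xi$ giving $\mathcal G(\Phi,v)$. By Proposition 5.1 and (4), the left side is
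$$\doteq\big(\Gamma(w)(4\pi)^{-w}L^S(1,{\rm Ad}\,\tau)\big)^2\,4^{-w}\,|\mathcal P(v,A)/\mathcal E|^2 .$$
On the right, (4) extracts one factor $\Gamma(w)(4\pi)^{-w}L^S(1,{\rm Ad}\,\tau)$. Two local integrals remain.

*The integral at $S$.* Insert (9), interchange the two integrals, and apply Lemma 6.1. The result is
$$\doteq\mathcal N\int_{{\rm PGL}_2(\mathbb Q_S)}\langle yv,v\rangle\,{\rm tr}\big(\tau(y)A\tau(y)^{-1}A^*\big)\,dy .$$
To justify the interchange, use Cartan coordinates $y={\rm diag}(a,1)$ and $s={\rm diag}(b,b^{-1})$ with $|a|,|b|\le1$. The Weil matrix coefficient is $O(|b|\min(|a|,|b|))$. The tempered coefficients and the volumes contribute $O(|a|^{-1/2-\epsilon}|b|^{-1-\epsilon})$. The product is $O(|ab|^{1/4-\epsilon})$, which is summable.

*The real integral.* A Rankin–Cohen bracket is unchanged when $d$ is replaced by the Maass–Shimura operator. Applying that operator $a$ times to a lowest-weight vector of weight $\mu$ multiplies its squared norm by $(4\pi)^{-2a}a!\,\Gamma(\mu+a)/\Gamma(\mu)$. Also $\|t^{j_0}e^{-2\pi t^2}\|^2=\Gamma(\mu')(4\pi)^{-\mu'}$. The summands of $\xi_\infty$ are orthogonal, so
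$$\|\xi_\infty\|^2=\frac{(4\pi)^{-j-1/2}}{\Sigma\,\Gamma(\mu)}.$$
The vector $\xi_\infty$ is a lowest-weight vector of weight $w$. By Schur orthogonality, the real integral is $\doteq\|\xi_\infty\|^2/(w-1)$.

Two applications of the duplication formula give
$$\frac1{(w-1)\Sigma}=\frac{\nu!\,\Gamma(\mu'+\nu)\,\Gamma(w-1-\nu)\,\Gamma(\mu+\nu)}{\Gamma(w)}\doteq4^{-w}\,\frac{\Gamma(w-k)\Gamma(w+k-1)}{\Gamma(w)} .$$

Let $I^{\rm h}$ be $I$ with $(\,,)$ replaced by $\langle\,,\rangle$ and $A^t$ replaced by $A^*$. Collecting the factors above,
$$\Big|\frac{\mathcal P(v,A)}{\mathcal E}\Big|^2\doteq\mathcal N'L_S(\tfrac12,\Pi)\,\frac{\Gamma(w-k)\Gamma(w+k-1)}{\Gamma(w)^2}\,\frac{L(\frac12,\Pi\times{\rm Ad}\,\tau)}{L(1,{\rm Ad}\,\tau)^2}\,I^{\rm h}(v,A).$$
Together with (13), this gives
$$\Lambda(\tfrac12,\Pi\otimes\epsilon_K)\,\Big|\frac{\mathcal P(v,A)}{\mathcal E}\Big|^2\doteq\frac{\Lambda(\frac12,\Pi\times{\rm Ad}\,\tau)}{\Lambda(1,{\rm Ad}\,\tau)^2}\,|\mathcal H_K(f)|^2\,I^{\rm h}(v,A).\tag{14}$$

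### 6.5 Removing the absolute values

Define real structures by $\bar v(a)=\overline{v(-a)}$ and $\bar A=(A^*)^t$. The map
$$(\phi,v)\mapsto\sum_m\overline{c(m,\bar\phi,\bar v)}\,q^m$$
has the same invariance and equivariance as $H$. Indeed, conjugating $\phi$ and conjugating Fourier coefficients each twist the metaplectic action by ${\rm diag}(-1,1)$. By (Θ) and multiplicity one for ${\rm Mp}_2$ [Wa], there is a constant $\zeta$ with
$$c(m,\bar\phi,\bar v)=\zeta\,\overline{c(m,\phi,v)}.$$
By (12), it follows that $\mathcal H_K(f)^2=(-1)^{k-1}\zeta\,|\mathcal H_K(f)|^2$.

Conjugating Fourier coefficients commutes with taking the $[g]$-part. For positive rational $n$, the conjugate of $W^\circ(n)\mathcal K\Phi(n)$ is $W^\circ(n)\mathcal K\bar\Phi(n)$, because the central character of $\tau$ is trivial at $n$. So Proposition 5.1 gives
$$\mathcal P(\bar v,\bar A)/\mathcal E=\zeta\,\overline{\mathcal P(v,A)/\mathcal E}.$$

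For real $v$ and $A$ we therefore have $(\mathcal P/\mathcal E)^2=\zeta|\mathcal P/\mathcal E|^2$ and $I^{\rm h}=I$. Multiplying (14) by $\zeta$ proves Theorem A for real $v,A$. Both sides are polynomial in $(v,A)$, so it holds in general. ∎

## 7. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* We recall how Hsieh's function is defined [Hs, §§3, 6]. For chosen families of test vectors, one takes Hida's coefficient of $e(d^tv^{[p]}\cdot u)$ along the dominant family. One multiplies it by the congruence number $\mathfrak c_{\mathbf g}$. One then divides by the square root of a function interpolating Ichino's tame local integrals.

On our plane $t=-k$. The coefficient is then $\mathcal P(v,A)$ with $A$ of rank one, and the product of local integrals is a constant multiple of $I(v,A)\ne0$. Thus, at good points,
$$\mathcal L^{\mathbf g}(\kappa,\lambda)^2=C_1\,\mathfrak c_{\mathbf g}(\lambda)^2\,\mathcal P(v,A)^2/I(v,A)$$
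with a constant $C_1\ne0$.

By definition,
$$\Omega_g=(-2i)^{w+1}(1-\gamma)(1-\gamma/p)\,\langle g,g\rangle/\mathfrak c_{\mathbf g}(\lambda).$$
Since the level is squarefree, (4) shows that $\langle g,g\rangle$ is a constant multiple of $2^{-w}\Lambda(1,{\rm Ad}\,\tau)$ along the family. Substituting in Theorem A, we find a constant $C\ne0$ such that at every good point
$$\mathcal L_K(\kappa)\,\mathcal L^{\mathbf g}(\kappa,\lambda)^2=C\cdot[\text{the value (2)}]\cdot\mathcal H_K(\kappa)^2.\tag{15}$$

If $\mathcal H_K=0$, then $\mathcal L^{\mathbf g}=0$, because good points are dense and $\mathcal L_K\ne0$.

Otherwise, define $\mathcal L^{\rm ad}=\mathcal L_K(\mathcal L^{\mathbf g})^2/(C\mathcal H_K^2)$. By (15), it takes the value (2) at every good point away from the finitely many zeros of $\mathcal H_K$. By density, it coincides with any function having that interpolation property. Finally, (3) converts the factorisation into (1). ∎

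*Proof of Corollary C.* Choose $K$ with $L(\frac12,\Pi\otimes\epsilon_K)\neq0$. The hypothesis on local signs gives $I\ne0$ (Prasad, Ichino).

For $k=1$, Step 3 of §4 shows that $\mathcal H_K(f)$ is a nonzero multiple of the $p$-adic logarithm of the Heegner point. By Gross–Zagier, it is nonzero exactly when $L'(\frac12,\Pi)\ne0$.

By Theorem A, $\mathcal P\neq0$ is therefore equivalent to $L'(\frac12,\Pi)\,L(\frac12,\Pi\times{\rm Ad}\,\tau)\ne0$. This product is $L'(\frac12,\Pi\times\tau\times\tau^\vee)$. ∎
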